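\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tG}{\widetilde{G}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{fact}{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title[Convex structures on Gromov--Thurston branched covers]
{Convex Projective Structures on Gromov--Thurston Branched Covers}
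\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kapovich found convex projective structures on some Gromov--Thurston manifolds of cone angle less than $2\pi$. We treat cone angles greater than $2\pi$. A closed hyperbolic cone-manifold with such an angle is strictly convex projective as soon as disjoint totally geodesic pages, cyclically numbered around the singular locus, divide this angle into acute sectors. This applies, in every dimension and every degree, to the cyclic branched covers built from a wedge of angle $\pi/m$ with $m\geq 3$.

With $N$ pages we obtain a family of structures of dimension $N-4$. None of them is invariant under a non-trivial deck transformation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the results}

An open subset $\Omega$ of the real projective space $\PP^n$ is \emph{properly convex} if it is bounded and convex in some affine chart. It is \emph{strictly convex} if, in addition, its boundary contains no segment.

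A properly (resp.\ strictly) convex projective structure on a closed $n$-manifold $X$ identifies $X$ with the quotient of such a set by a discrete group of projective transformations acting freely. We write $\beta(X)$ for the space of properly convex structures on $X$ up to isotopy. Hyperbolic structures are strictly convex, and so are the deformations obtained from them by bending along totally geodesic hypersurfaces (Johnson and Millson \cite{JM}, Koszul \cite{Ko}, Benoist \cite{Be1}). Strictly convex structures on manifolds with no hyperbolic metric were found by Benoist \cite{Be2} in dimension $4$ and by Kapovich \cite{Ka} in every dimension $n\geq4$.

Kapovich's manifolds belong to a family introduced by Gromov and Thurston \cite{GT}. Take a \emph{wedge} $W$, that is, a compact hyperbolic manifold bounded by two totally geodesic faces which meet at an angle $\pi/m$. Gluing $2r$ copies of $W$ around the corner gives a closed manifold $X_r(W)$, with a hyperbolic metric of cone angle $2\pi r/m$. The manifold $X_m(W)$ is hyperbolic, and $X_{km}(W)$ is a cyclic branched cover of it of degree $k$.

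The examples of \cite{Ka} are obtained by removing wedges, so their cone angle is less than $2\pi$. For cone angles greater than $2\pi$, Monclair, Schlenker and Tholozan \cite{MST} realize $X_r(W)$ as a Cauchy hypersurface of an anti-de Sitter spacetime. To our knowledge, the existence of a convex projective structure was open for these angles in every dimension $n\geq4$, and in particular for the branched covers. We prove the following.

\begin{thmA}
Let $W$ be a wedge of dimension $n\geq3$ and angle $\pi/m$, with $m\geq3$. For every $r\geq m$, the manifold $X_r(W)$ has a strictly convex projective structure. For $3\leq r<m$, it has a properly convex projective structure.
\end{thmA}

The branched covers are the manifolds with which Gromov and Thurston showed that negative curvature cannot be uniformly pinched. Hence:

\begin{coro}
For every $n\geq4$ and every $a\geq1$, there is a closed strictly convex projective $n$-manifold which has no Riemannian metric with sectional curvature in $[-a,-1]$.
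\end{coro}

For cone angles greater than $2\pi$, the proof does not use the symmetries of $X_r(W)$. It applies to the cone-manifolds that we call \emph{acute hyperbolic books} (Definition \ref{book}). In such a manifold, $N$ totally geodesic pages issue from the singular locus, and consecutive pages make acute angles, which need not be equal.

\begin{thmB}
Let $X$ be an acute hyperbolic book of dimension $n\geq3$, with $N$ pages and cone angle greater than $2\pi$. There is a continuous injection of a non-empty manifold of dimension $N-4$ into $\beta(X)$, whose image consists of strictly convex structures.
\end{thmB}

The right-angled case $m=2$ is not covered, and we explain in \S\ref{concl} why the method cannot reach it.

We follow the scheme used by Marquis \cite{Ma}, after Goldman \cite{Go}, for convex projective surfaces of finite volume. Pieces are glued along walls with a bulging parameter. The gluing is encoded by a plane convex figure subject to one matrix relation. Convexity is then checked by showing that being joined by a segment is an open and closed condition. In \cite{Ma} the figure is a hexagon; here it is a closed curve made of arcs of ellipses.

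Several ingredients come from elsewhere. Bending along walls that meet in codimension two, and the resulting equation on a product of $2\times2$ matrices, appear in \cite{Ka}. Blayac and Viaggi \cite{BV} use such bendings at small cone angles to construct non-strictly convex examples, and Monroe \cite{Mo} studies branched bending of hyperbolic manifolds. Closing conditions are expressed by polygons in \cite{GT} and \cite{MST}, for other geometries.

The new point is a solution of the equation when the cone angle exceeds $2\pi$. It is built from two convex hyperbolic polygons of equal perimeter. The side lengths of the first are used as bulging parameters with a plus sign, and those of the second with a minus sign. This breaks the rotational symmetry of $X_r(W)$. We show, with the Blaschke--Santal\'o inequality, that every solution must break it.

Here is the plan. Section \ref{prelim} contains the definitions and the facts that we quote. Section \ref{constr} attaches a convex structure to each solution of the equation, and then solves the equation. Section \ref{moduli} studies the set of solutions and concludes.

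\section{Preliminaries}\label{prelim}

Throughout, $n\geq3$, and $\HH^n\subset\R^{n+1}$ is the upper sheet of the hyperboloid.

\subsection{Hyperbolic books}

Let $\theta=(\theta_1,\dots,\theta_N)\in(0,\pi)^N$, with indices taken modulo $N$, and let $\Theta=\theta_1+\dots+\theta_N$. Put $e(s)=(\cos s,\sin s)$ and
\[
E_i=\{\lambda e(s)\mid \lambda\geq0,\ 0\leq s\leq\theta_i\}.
\]
Glue the side $s=\theta_i$ of $E_i$ isometrically to the side $s=0$ of $E_{i+1}$, and call this ray $L_i$. The result is a Euclidean cone $E$ of angle $\Theta$. We write $|y|$ for the distance from $y\in E$ to the apex, and $x=(x_0,x')$ for a point of $\R\times\R^{n-2}$. Set
\[
Y=\Big\{(x,y)\in\R^{n-1}\times E \ \Big|\ x_0=\sqrt{1+|x'|^2+|y|^2}\Big\}.
\]
The part of $Y$ over $E_i$ is a dihedral sector of angle $\theta_i$ in $\HH^n$, and we give $Y$ the resulting length metric. The \emph{binding} of $Y$ is the set $\{y=0\}$. Its \emph{$i$-th page} is $\{y\in L_i,\ y\neq0\}$, co-oriented from $E_i$ towards $E_{i+1}$.

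\begin{defi}\label{book}
A \emph{hyperbolic book of type $\theta$} is a closed connected $n$-manifold $X$ with a length metric, a non-empty subset $C$ (the binding), and disjoint co-oriented hypersurfaces $P_1,\dots,P_N$ of $X\setminus C$ (the pages), subject to the following condition. Every point has a neighbourhood isometric to an open subset of $Y$, by an isometry which respects the binding and the numbered, co-oriented pages.

The \emph{cone angle} of $X$ is $\Theta$. The book is \emph{acute} if $\theta_i<\pi/2$ for all $i$.
\end{defi}

The binding and the pages may be disconnected. If $\Theta\geq2\pi$, the metric is locally $\mathrm{CAT}(-1)$, so $\pi_1(X)$ is Gromov hyperbolic (see \cite{GT,MST}). Strict convexity will then come from the following result.

\begin{fact}[Benoist \cite{Be1}]\label{benoist}
A properly convex structure on a closed manifold is strictly convex if and only if the fundamental group is Gromov hyperbolic.
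\end{fact}

\subsection{Gromov--Thurston manifolds}

A \emph{wedge of angle $\pi/m$} is a compact connected hyperbolic $n$-manifold with corners $W$ whose boundary is the union of two totally geodesic faces, possibly disconnected. The faces are required to meet exactly along their common non-empty boundary, at the angle $\pi/m$. Orientable wedges exist for all $n\geq3$ and $m\geq3$; see \cite{GT,Ka,BV}.

Take copies $W_1,\dots,W_{2r}$ of $W$, indexed modulo $2r$. Glue $W_i$ to $W_{i+1}$ by the identity of the first face if $i$ is odd, and of the second face if $i$ is even. The result $X_r(W)$ is a hyperbolic book with $2r$ pages and all angles equal to $\pi/m$. It is acute when $m\geq3$. Reducing the indices modulo $2m$ defines the cyclic branched cover $X_{km}(W)\to X_m(W)$. Its deck transformations shift the indices by multiples of $2m$.

\begin{fact}[Gromov--Thurston \cite{GT}]\label{pinch}
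Let $n\geq4$ and $a\geq1$, and let $W$ be an orientable wedge of angle $\pi/m$. For some $k$, the branched cover $X_{km}(W)$ has no Riemannian metric with sectional curvature in $[-a,-1]$.
\end{fact}

This fact is used only for the Corollary.

\section{Construction of the convex structures}\label{constr}

Let $\tG$ be the universal cover of the group $\GL_2^+(\R)$ of matrices with positive determinant. The one-parameter groups
\[
R(s)=\begin{pmatrix}\cos s&-\sin s\\ \sin s&\cos s\end{pmatrix},
\qquad
D(t)=\begin{pmatrix}1&0\\0&e^t\end{pmatrix}
\]
and the positive scalars lift to one-parameter subgroups of $\tG$, which we denote in the same way. The scalars and $R(\pi)$ are central in $\tG$. The \emph{space of bulging parameters} is
\[
\B_\theta=\big\{t\in\R^N \ \big|\ R(\theta_1)D(t_1)\cdots R(\theta_N)D(t_N)=R(2\pi)\ \text{ in }\tG\big\}.
\]

\begin{theo}\label{main}
Let $X$ be an acute hyperbolic book of type $\theta$.
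\begin{enumerate}
\item Each $t\in\B_\theta$ defines a properly convex projective structure on $X$.
\item If $\Theta\geq2\pi$, then $\B_\theta$ is not empty.
\item If $\Theta<2\pi$, the $\theta_i$ are all equal, and $N\geq6$ is even, then $\B_\theta$ is not empty.
\end{enumerate}
\end{theo}

The first point is proved in \S\ref{point1}, in three steps. We turn $t$ into a convex curve, we use this curve to develop $X$, and we show that the developing map is an embedding with properly convex image. The second point is the main one and is proved in \S\ref{point2}. The third is a short computation, given in \S\ref{point3}.

\subsection{Proof of the first point of Theorem \ref{main}}\label{point1}

Fix $t\in\B_\theta$.

\subsubsection{The plane object}

Define matrices $A_i\in\GL_2^+(\R)$ by
\[
A_1=I,\qquad A_{i+1}=A_iR(\theta_i)D(t_i).
\]
Then $A_{N+1}=A_1$. Since $D(t_i)$ fixes $e(0)$, we have $A_ie(\theta_i)=A_{i+1}e(0)$. So there is a continuous map $\psi:E\to\R^2$ which is equal to $A_i$ on $E_i$.

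\begin{lemm}\label{curve}
The map $\psi$ is a homeomorphism, and $K=\psi(\{|y|\leq1\})$ is a strictly convex body with $C^1$ boundary.
\end{lemm}

\begin{proof}
Consider the loop in $\GL_2^+(\R)$ which goes from $A_i$ to $A_iR(\theta_i)$ along $A_iR(s)$, and then to $A_{i+1}$ along $A_iR(\theta_i)D(s)$. By the definition of $\B_\theta$, it is homotopic to $(R(s))_{0\leq s\leq2\pi}$. Each of its two columns therefore winds once around the origin.

The first column traces the closed curve $\psi(\{|y|=1\})$, which consists of the arcs $s\mapsto A_ie(s)$. Its argument increases strictly along each arc. Hence the curve meets each ray from the origin exactly once, and $\psi$ is a homeomorphism.

The second column is the tangent vector of these arcs. At a junction it is multiplied by $e^{t_i}>0$, so the tangent direction is continuous. This direction turns strictly monotonically, and makes one full turn. The curve is therefore strictly convex.
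\end{proof}

Let $\nu(y)=\inf\{\lambda>0\mid y\in\lambda K\}$. This function is convex and positively homogeneous, and $\nu(\psi(y))=|y|$. So $\Psi(x,y)=(x,\psi(y))$ is a homeomorphism from $Y$ onto the hypersurface
\[
\Hyp=\Big\{(x,y)\in\R^{n-1}\times\R^2\ \Big|\ x_0=\sqrt{1+|x'|^2+\nu(y)^2}\Big\}.
\]
Let $\Sph^n$ be the sphere of rays in $\R^{n+1}$.

\begin{lemm}\label{model}
\leavevmode
\begin{enumerate}
\item Radial projection maps $\Hyp$ homeomorphically onto an open subset of a hemisphere of $\Sph^n$.
\item If $a,b,c\in\Hyp$, $a\neq c$, and $b=\lambda a+\mu c$ with $\lambda,\mu>0$, then $\lambda+\mu<1$.
\item For each $a\in\Hyp$ there is a linear form which is equal to $1$ at $a$ and is greater than $1$ on $\Hyp\setminus\{a\}$.
\end{enumerate}
\end{lemm}

\begin{proof}
The set $\Hyp$ is the graph of $f(x',y)=\|(1,x',\nu(y))\|$, where the norm is Euclidean. The convexity of $\nu$ and the triangle inequality show that $f$ is convex. Equality at the midpoint of two points forces them to have the same $x'$, and forces $\nu$ to take the same value at the two points and at the midpoint. Since $K$ is strictly convex, the points coincide. So $f$ is strictly convex.

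The function $h=(x_0^2-|x'|^2-\nu(y)^2)^{1/2}$ is continuous and homogeneous of degree one on the open cone $x_0>(|x'|^2+\nu(y)^2)^{1/2}$, and $\Hyp=\{h=1\}$. This gives (1). The points strictly above the graph are those where $h>1$. In (2), the point $b/(\lambda+\mu)$ is one of them, so $\lambda+\mu<1$.

For (3), take a supporting hyperplane of the epigraph at $a$. It meets $\Hyp$ only at $a$. It does not contain the origin, because $2a$ is interior to the epigraph. So it is the level set $\{\varphi=1\}$ of a linear form, and $\varphi\geq1$ on the epigraph since $\varphi(2a)=2$.
\end{proof}

\subsubsection{Construction of the developing map}

Call \emph{$t$-chart} a continuous map $F$, from an open subset of $X$ or of its universal cover $\tX$ to $\R^{n+1}$, with the following two properties.
\begin{itemize}
\item Near a point outside the binding and the pages, $F=B\circ\delta$, where $\delta$ is an isometric embedding into $\HH^n$ and $B\in\GL_{n+1}(\R)$.
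\item Near a point of the $i$-th page, there are such $\delta$ and $B$ with $F=B\circ\delta$ on the negative side and $F=BS\circ\delta$ on the positive side. Here $S$ is the identity on the hyperplane spanned by the image of the page, and multiplies its Lorentzian normal by $e^{t_i}$.
\end{itemize}
The map $S$ is the analogue of the bulging matrix $U^v$ of \cite{Go,Ma}.

The relation $A_{i+1}=A_iR(\theta_i)D(t_i)$ says that $\Psi$ has these two properties. Hence every point of $X$ lies in the domain of a $t$-chart which is a homeomorphism onto an open subset of $\Hyp$.

Let $F$ and $F'$ be two $t$-charts on a connected open set $U$. Outside the binding we have $F'=gF$ for a unique locally constant map $g$ with values in $\GL_{n+1}(\R)$. The binding is a submanifold of codimension two, so it does not disconnect $U$. Thus $g$ is constant, and $F'=gF$ on $U$ by continuity.

Continuation along paths now gives a $t$-chart $F:\tX\to\R^{n+1}$ and a representation $\rho_t:\pi_1(X)\to\GL_{n+1}(\R)$ such that $F(\gamma p)=\rho_t(\gamma)F(p)$. Let $\dev:\tX\to\Sph^n$ be the radial projection of $F$. By Lemma \ref{model}, it is a local homeomorphism.

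\subsubsection{A convexity lemma}

The next proposition completes the proof of the first point. It is a form of the convexity criterion of Koszul \cite{Ko}; see also \cite{CLT}. Our hypersurface is only piecewise smooth, so we give a direct proof on the pattern of \cite{Ma}.

\begin{prop}\label{conv}
The map $\dev$ is a homeomorphism onto a properly convex open set.
\end{prop}

A \emph{segment} in $\tX$ is a path which is constant, or whose image under $\dev$ moves strictly monotonically along a great circle. For $p\in\tX$, Lemma \ref{model}(3) provides a linear form $\varphi_p$ such that the continuous function
\[
u_p=\varphi_p\circ F:\tX\to\R
\]
is equal to $1$ at $p$ and is greater than $1$ at all other points near $p$.

\begin{lemm}\label{increase}
The function $u_p$ is strictly increasing along every non-constant segment starting at $p$.
\end{lemm}

\begin{proof}
Otherwise $u_p$ has a local maximum at an interior point $b$ of the segment, with $u_p(b)>1$. Take points $a$ and $c$ of the segment close to $b$, one on each side. By Lemma \ref{model}(2), $F(b)=\lambda F(a)+\mu F(c)$ with $\lambda,\mu>0$ and $\lambda+\mu<1$. Then $u_p(b)\leq(\lambda+\mu)u_p(b)$, which is absurd.
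\end{proof}

In particular, a segment starting at $p$ develops into the open hemisphere $\{\varphi_p>0\}$. If it is not constant, it develops injectively onto an arc of length less than $\pi$.

\begin{lemm}\label{joined}
Any two points of $\tX$ are joined by a segment.
\end{lemm}

We first deduce the proposition from this lemma.

\begin{proof}[Proof of Proposition \ref{conv}]
Two distinct points are joined by a non-constant segment, so they have distinct images, and the short arc between these images lies in $\dev(\tX)$. Thus $\dev$ is a homeomorphism onto a convex open set $\Omega$. Moreover $u_p(q)>1$ whenever $q\neq p$.

Suppose that the closure of the cone over $\Omega$ contains a line $\R v$. Each $\varphi_p$ is non-negative on this closure, so $\varphi_p(v)=0$ for all $p$. Fix $p$. For small $s\neq0$ we can write $F(p)+sv=\lambda F(q)$ with $\lambda>0$. Here $q\neq p$, because $v$ is not a multiple of $F(p)$. Applying $\varphi_p$ gives $\lambda=1/u_p(q)<1$. Applying $\varphi_q$ gives $\lambda=u_q(p)>1$. This contradiction shows that $\Omega$ is properly convex. In particular it projects injectively to $\PP^n$.
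\end{proof}

\subsubsection{Proof of Lemma \ref{joined}}

Let $d$ be the length metric on $\tX$, which is proper. Call an open set $U\subset\tX$ \emph{small} if $F$ maps it homeomorphically onto an open subset of $g\Hyp$ for some $g\in\GL_{n+1}(\R)$, and $\dev(U)$ is convex. The small sets form a $\pi_1(X)$-invariant open cover. Since $X$ is compact, there is $\varepsilon>0$ such that every ball of radius $3\varepsilon$ lies in a small set.

\begin{lemm}\label{gain}
There is $\kappa\in(0,1)$ with the following property. If $d(a,b)=d(b,c)=\varepsilon$ and $F(b)=\lambda F(a)+\mu F(c)$ with $\lambda,\mu\geq0$, then $\lambda+\mu\leq\kappa$.
\end{lemm}

\begin{proof}
The three points lie in a small set, on which $\dev$ is injective. As $b$ differs from $a$ and from $c$, we get $\lambda,\mu>0$ and $a\neq c$. So $\lambda+\mu<1$ by Lemma \ref{model}(2). The tuples $(a,b,c,\lambda,\mu)$ under consideration form a closed subset of $\tX^3\times[0,1]^2$, which is compact modulo $\pi_1(X)$. Hence $\lambda+\mu$ attains its maximum on it.
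\end{proof}

Fix $p\in\tX$, and let $V$ be the set of points joined to $p$ by a segment. It contains $p$. Since $\tX$ is connected, Lemma \ref{joined} follows from the next two lemmas.

\begin{lemm}
The set $V$ is open.
\end{lemm}

\begin{proof}
Let $\sigma$ be a segment from $p$ to $q$. The local homeomorphism $\dev$ is injective on the compact set $\sigma$, hence on an open neighbourhood $U$ of $\sigma$. For $q'$ close to $q$, the short arc from $\dev(p)$ to $\dev(q')$ lies in $\dev(U)$. It lifts to a segment from $p$ to $q'$.
\end{proof}

\begin{lemm}
The set $V$ is closed.
\end{lemm}

\begin{proof}
Let $\sigma$ be a segment from $p$ to a point $q$. Put $p_0=p$, and let $p_{j+1}$ be the first point of $\sigma$ after $p_j$ at distance $\varepsilon$ from $p_j$, as long as there is one. Let $p_l$ be the last point so defined. For $1\leq j<l$, the vector $F(p_j)$ is a non-negative combination of $F(p_{j-1})$ and $F(p_{j+1})$. Lemmas \ref{increase} and \ref{gain} give $u_p(p_j)\leq\kappa\,u_p(p_{j+1})$. Therefore
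\begin{equation}\label{steps}
u_p(q)\geq\kappa^{1-l}.
\end{equation}

Now let $q_k\in V$ converge to $q\in\tX$, and subdivide in this way a segment $\sigma_k$ from $p$ to $q_k$. The numbers $u_p(q_k)$ are bounded, so by \eqref{steps} the number of pieces is bounded. After extraction this number is constant and the subdivision points converge, say to $p_0,\dots,p_l$ and $p_{l+1}=q$. We have $d(p_j,p_{j+1})\leq\varepsilon$, so $p_j$ and $p_{j+1}$ are joined by a segment inside a small set.

Since $u_p(q)\geq1$, the arcs $\dev(\sigma_k)$ converge to the short arc from $\dev(p)$ to $\dev(q)$. The points $\dev(p_j)$ lie on this arc in the order of their indices. The concatenation of our segments, with the constant ones removed, is therefore a segment from $p$ to $q$.
\end{proof}

\subsection{Proof of the second point of Theorem \ref{main}}\label{point2}

If $\Theta=2\pi$, then $0\in\B_\theta$. From now on $\Theta>2\pi$. We will write $R(2\pi)$ as a product of two half-turns, $e^{P}R(\pi)$ and $e^{-P}R(\pi)$.

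\subsubsection{Construction of a half-turn}

For $z\in\R$, put
\[
J_z=\begin{pmatrix}-\sinh z&-\cosh z\\ \cosh z&\sinh z\end{pmatrix}.
\]
We have $J_z^2=-I$, so $\exp(sJ_z)=(\cos s)I+(\sin s)J_z$ as matrices. In $\tG$, the element $\exp(\pi J_z)$ is a lift of $-I$ which depends continuously on $z$. Its value at $z=0$ gives
\begin{equation}\label{half}
\exp(\pi J_z)=R(\pi)\quad\text{in }\tG.
\end{equation}
For $\alpha\in[0,\pi/2)$, define $\omega=\omega(\alpha,z)\in[0,\pi/2)$ and $\ell=\ell(\alpha,z)\in\R$ by
\[
\sin\omega=\frac{\sin\alpha}{\cosh z},\qquad \sinh\ell=\tan\alpha\,\tanh z.
\]
The function $\omega$ is even in $z$, the function $\ell$ is odd in $z$, and both vanish when $\alpha=0$.

\begin{lemm}\label{vertex}
In $\tG$ we have $D(\ell)R(\alpha)D(\ell)=e^{\ell}\exp(\omega J_z)$.
\end{lemm}

\begin{proof}
As matrices,
\[
e^{-\ell}D(\ell)R(\alpha)D(\ell)=
\begin{pmatrix}e^{-\ell}\cos\alpha&-\sin\alpha\\ \sin\alpha&e^{\ell}\cos\alpha\end{pmatrix}.
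\]
The definitions give $\sin\alpha=\sin\omega\cosh z$ and $\sinh\ell\cos\alpha=\sin\omega\sinh z$. They also give
\[
\cosh^2\ell\,\cos^2\alpha=\cos^2\alpha+\sin^2\alpha\,\tanh^2z=1-\frac{\sin^2\alpha}{\cosh^2z}=\cos^2\omega .
\]
So the matrix above is $(\cos\omega)I+(\sin\omega)J_z$. In $\tG$, both sides of the identity are continuous in $\alpha$ and trivial at $\alpha=0$, so they agree there too.
\end{proof}

Let $\Delta=\{\alpha\in[0,\pi/2)^N\mid\sum\alpha_i\geq\pi\}$. For $\alpha\in\Delta$, the function $z\mapsto\sum\omega(\alpha_i,z)$ decreases strictly on $[0,\infty)$, from $\sum\alpha_i$ towards $0$. It takes the value $\pi$ at a unique point $z(\alpha)\geq0$. By strict monotonicity, $z(\alpha)$ is continuous in $\alpha$. Put
\[
\ell_i(\alpha)=\ell(\alpha_i,z(\alpha)),\qquad P(\alpha)=\sum_i\ell_i(\alpha).
\]
The function $P$ is continuous and non-negative on $\Delta$. It vanishes exactly when $\sum\alpha_i=\pi$. Apply Lemma \ref{vertex} to each $\alpha_i$ with $z=\pm z(\alpha)$, and multiply. By \eqref{half} we obtain, for either choice of sign,
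\begin{equation}\label{polygon}
\prod_{i=1}^N D(\pm\ell_i(\alpha))\,R(\alpha_i)\,D(\pm\ell_i(\alpha))=e^{\pm P(\alpha)}R(\pi).
\end{equation}

\begin{rem}
On the hyperbolic plane, $R(\alpha)$ acts as a rotation of angle $2\alpha$ and $D(t)$ as a translation of length $|t|$. Formula \eqref{polygon} describes the classical polygon with exterior angles $2\alpha_i$ circumscribed about a circle \cite[\S7.16]{Bea}. The circle has radius $z(\alpha)$ and the polygon has perimeter $2P(\alpha)$. This is where the angles must be acute.
\end{rem}

\subsubsection{Balancing the two half-turns}

Divide $[0,\Theta]$ into consecutive closed intervals $I_1,\dots,I_N$ of lengths $\theta_1,\dots,\theta_N$. For $s\in[\pi,\Theta-\pi]$, let $\alpha_i'(s)$ be the length of $I_i\cap[0,s]$, and let $\alpha_i''(s)=\theta_i-\alpha_i'(s)$. Both $\alpha'(s)$ and $\alpha''(s)$ belong to $\Delta$. The continuous function
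\[
s\longmapsto P(\alpha'(s))-P(\alpha''(s))
\]
is negative at $s=\pi$ and positive at $s=\Theta-\pi$, because $\Theta>2\pi$. Fix a zero $s$ of it, and call $P$ the common value of the two terms.

Choose $j$ with $s\in I_j$. Write $a_i=\ell_i(\alpha'(s))$, $b_i=\ell_i(\alpha''(s))$, $\theta'=\alpha_j'(s)$ and $\theta''=\alpha_j''(s)$, so that $\theta'+\theta''=\theta_j$.

We use \eqref{polygon} for $\alpha'(s)$ with the plus sign, and for $\alpha''(s)$ with the minus sign. Factors with angle zero are trivial. The right-hand sides are central, so the factors of each product may be permuted cyclically. This gives
\begin{align*}
D(a_j+a_1)R(\theta_1)D(a_1+a_2)\cdots D(a_{j-1}+a_j)R(\theta')&=e^{P}R(\pi),\\
R(\theta'')D(-b_j-b_{j+1})\cdots R(\theta_N)D(-b_N-b_j)&=e^{-P}R(\pi).
\end{align*}
Multiply the first line by the second. The factors $R(\theta')$ and $R(\theta'')$ merge into $R(\theta_j)$, and the product is the central element $R(2\pi)$. Finally, move the first factor to the end. We find that $\B_\theta$ contains the vector $t$ given by
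\[
t_i=\begin{cases}
a_i+a_{i+1}&\text{if }1\leq i<j,\\
-b_i-b_{i+1}&\text{if }j\leq i<N,\\
a_j+a_1-b_N-b_j&\text{if }i=N.
\end{cases}
\]
This proves the second point.

\begin{rem}
For $X_r(W)$ with $r\geq m$ there is a closed formula. Apply Lemma \ref{vertex} with $\alpha=\pi/m$ and $\omega=\pi/r$. Then $\B_\theta$ contains
\[
t=(\underbrace{\tau,\dots,\tau}_{r},\underbrace{-\tau,\dots,-\tau}_{r}),
\qquad\text{where}\quad \cosh\frac{\tau}{2}=\frac{\cos(\pi/r)}{\cos(\pi/m)}.
\]
\end{rem}

\subsection{Proof of the third point of Theorem \ref{main}}\label{point3}

This is the range of cone angles considered in \cite{Ka,BV}, and a periodic solution exists. Write $N=2r$ and $\theta_i=\alpha$, so that $r\geq3$ and $\alpha<\pi/r$. The element
\[
g(\tau)=R(\alpha)D(\tau)R(\alpha)D(-\tau)
\]
has determinant $1$ and trace $2(\cos^2\alpha-\sin^2\alpha\cosh\tau)$. For $\tau\geq0$ the trace decreases from $2\cos2\alpha$ to $-\infty$. It reaches the value $2\cos(2\pi/r)>-2$ at some $\tau_0$.

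On $[0,\tau_0]$ the element $g(\tau)$ is elliptic, and $g(0)=R(2\alpha)$. By continuity it is conjugate in $\tG$ to $R(s)$ for some $s\in(0,\pi)$. Hence $g(\tau_0)$ is conjugate to $R(2\pi/r)$, and $g(\tau_0)^r=R(2\pi)$. Thus $(\tau_0,-\tau_0,\dots,\tau_0,-\tau_0)\in\B_\theta$.

\section{The space of bulging parameters}\label{moduli}

\begin{theo}\label{space}
Let $X$ be an acute hyperbolic book of type $\theta$, with $\Theta>2\pi$.
\begin{enumerate}
\item The set $\B_\theta$ is a submanifold of $\R^N$ of dimension $N-4$.
\item The map $\B_\theta\to\beta(X)$ is continuous and injective.
\item A non-trivial cyclic shift of the indices which preserves $\theta$ fixes no point of $\B_\theta$.
\end{enumerate}
\end{theo}

For $t\in\B_\theta$ we keep the notation $A_i$ and $K$ of \S\ref{point1}, and we put $d_i=\det A_i$. Thus $d_{i+1}=e^{t_i}d_i$.

\subsection{Smoothness}

Let $\Phi(t)=R(\theta_1)D(t_1)\cdots R(\theta_N)D(t_N)$. As $\tG$ has dimension $4$, it suffices to show that $\Phi$ is a submersion at each $t\in\B_\theta$. We have
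\[
\frac{\partial\Phi}{\partial t_i}\,\Phi^{-1}=A_{i+1}\begin{pmatrix}0&0\\0&1\end{pmatrix}A_{i+1}^{-1}.
\]
Let $Z$ be a $2\times2$ matrix orthogonal to these $N$ matrices for the trace form, and let $T$ be its trace. We must show that $Z=0$. By hypothesis, for every $i$ modulo $N$,
\[
Z_i:=A_i^{-1}ZA_i=\begin{pmatrix}T&v_i\\ w_i&0\end{pmatrix}
\]
for some numbers $v_i$ and $w_i$. Moreover $R(\theta_i)^{-1}Z_iR(\theta_i)=D(t_i)Z_{i+1}D(t_i)^{-1}$. The lower right entry of this identity gives $v_i+w_i=T\tan\theta_i$. The off-diagonal entries then give
\[
e^{-t_i}v_{i+1}=v_i-T\tan\theta_i,\qquad e^{t_i}w_{i+1}=w_i-T\tan\theta_i .
\]
Divide the first relation by $d_i$ and sum over $i$. The terms $v_i/d_i$ cancel, and we are left with $T\sum\tan\theta_i/d_i=0$. The angles are acute, so $T=0$.

It follows that $w_i=-v_i$ and $v_{i+1}=e^{t_i}v_i=e^{-t_i}v_i$. Since $\Theta\neq2\pi$, some $t_i$ is non-zero. For this index $v_i=0$, so $Z_i=0$ and $Z=0$.

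\subsection{Injectivity}

Fix a point of $\tX$ over the binding, and identify a neighbourhood of it with an open subset of $Y$. Let $F_t$ be the $t$-chart on $\tX$ which is equal to $\Psi$ there. On a compact set, $F_t$ is obtained by finitely many continuations, so it depends continuously on $t$. The map $\B_\theta\to\beta(X)$ is therefore continuous.

Remove from $\tX$ the lifts of the binding and of the pages. Let $U_i$ be the component which contains the $i$-th sector at the chosen point, and let $\Gamma_i$ be its stabilizer in $\pi_1(X)$. Put $B_i(t)=I_{n-1}\oplus A_i(t)$. The map $B_i(t)^{-1}F_t:U_i\to\HH^n$ is a local isometry. It does not depend on $t$, since this is true near the chosen point. Hence
\[
\rho_t(\gamma)=B_i(t)\,h_i(\gamma)\,B_i(t)^{-1}\qquad(\gamma\in\Gamma_i),
\]
where $h_i:\Gamma_i\to\mathrm{O}(n,1)$ is the hyperbolic holonomy of $U_i/\Gamma_i$.

We claim that the Zariski closure of $h_i(\Gamma_i)$ contains $\SO_0(n,1)$. Consider the two faces of the metric completion of $U_i/\Gamma_i$ at the chosen corner. Each is a compact hyperbolic manifold of dimension $n-1\geq2$ with totally geodesic boundary, so it is its own convex core. Its holonomy is thus non-elementary and preserves no proper totally geodesic subspace of $\HH^{n-1}$. The Zariski closure of this holonomy therefore contains $\SO_0(n-1,1)$. The two faces develop into distinct hyperplanes, and the two corresponding copies of $\SO_0(n-1,1)$ generate $\SO_0(n,1)$. This proves the claim. In particular, $h_i(\Gamma_i)$ has trivial centralizer in $\mathrm{PGL}_{n+1}(\R)$.

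Suppose that $t$ and $t'$ define the same point of $\beta(X)$. Then some $g\in\GL_{n+1}(\R)$ conjugates $\rho_t$ to $\rho_{t'}$ projectively. By the above, $gB_i(t)=\lambda_iB_i(t')$ for some scalars $\lambda_i$. Taking $i=1$ shows that $g=\lambda_1I$. Restricting to $\R^{n-1}$ shows that $\lambda_i=\lambda_1$. So $A_i(t)=A_i(t')$ for all $i$, and $t=t'$.

\subsection{Absence of symmetry}

We use the Blaschke--Santal\'o inequality \cite{Sc}. It states that if a plane convex body $K$ has its centroid at the origin, and $K^\circ$ is its polar body, then their areas satisfy $|K|\,|K^\circ|\leq\pi^2$.

Suppose that $\theta$ and $t\in\B_\theta$ are both invariant under a non-trivial shift. They are then invariant under the shift by a divisor $k<N$ of $N$. The matrix $g=A_{k+1}$ satisfies $A_{i+k}=gA_i$. So it has finite order, and it permutes the arcs of $\partial K$ non-trivially. Since $\det g>0$, it is conjugate to a non-trivial rotation, and it fixes only the origin. The centroid of $K$ is therefore the origin.

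The boundary of $K$ consists of the arcs $A_ie(s)$, $0\leq s\leq\theta_i$. The tangent line at $A_ie(s)$ is $\{y\mid\langle (A_i^{\top})^{-1}e(s),y\rangle=1\}$, so the boundary of $K^\circ$ consists of the arcs $(A_i^{\top})^{-1}e(s)$. Hence
\[
|K|=\frac12\sum_i\theta_id_i,\qquad |K^\circ|=\frac12\sum_i\frac{\theta_i}{d_i}.
\]
The Cauchy--Schwarz inequality gives $\Theta^2\leq4\,|K|\,|K^\circ|\leq4\pi^2$. This contradicts $\Theta>2\pi$, and completes the proof of Theorem \ref{space}.

\subsection{Conclusion}\label{concl}

\begin{proof}[Proof of Theorems A and B and of the Corollary]
Let $X$ be an acute hyperbolic book with $\Theta\geq2\pi$. By Theorem \ref{main}, the set $\B_\theta$ is not empty and its points define properly convex structures on $X$. The group $\pi_1(X)$ is Gromov hyperbolic, so these structures are strictly convex by Fact \ref{benoist}. Together with the first two points of Theorem \ref{space}, this proves Theorem B.

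The manifold $X_r(W)$ is an acute book with $2r$ pages and cone angle $2\pi r/m$. Theorem A follows from the previous paragraph when $r\geq m$, and from points (1) and (3) of Theorem \ref{main} when $3\leq r<m$. The Corollary follows from Theorem A and Fact \ref{pinch}.
\end{proof}

\begin{rem}
A deck transformation of $X_{km}(W)\to X_m(W)$ acts on our structures by shifting $t$. By points (2) and (3) of Theorem \ref{space}, a non-trivial deck transformation fixes none of them in $\beta(X_{km}(W))$. We make no claim about invariant structures which are not obtained by bulging along the pages.
\end{rem}

\begin{rem}
If all the $\theta_i$ are equal to $\pi/2$, each $A_i$ permutes the coordinate axes, so each arc $A_ie(s)$ sweeps exactly one quadrant. Then $\B_\theta$ is empty unless $N=4$. For a branched cover built from a right-angled wedge, our method therefore needs additional pages. When there are none, we do not know whether a convex projective structure exists.
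\end{rem}

\end{document}
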